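\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\St}{\mathbf S}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}

\title[Strichartz estimates on arbitrary flat tori]{Long time Strichartz estimates for the Schr\"odinger equation on arbitrary flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to subpolynomial factors, the best constant in the long time $L^p$ Strichartz estimate on every flat torus of dimension $d$, for all $p\geq 2d+4$. For $d=2$, this removes the genericity assumption from a theorem of Deng, Germain, Guth and Rydin Myerson. We also prove their conjecture on generic tori for all real $p\geq\min(2d+4,10\sqrt d+4)$, and improve their two-dimensional bounds for $4<p<8$.
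\end{abstract}

\maketitle

\section{Introduction}

\subsection{The question}
In coordinates given by a basis of its lattice, a flat torus becomes $\T^d=\R^d/\Z^d$, and its Schr\"odinger flow becomes
$$
u(t,x)=e^{it\widetilde\Delta}f(x)=\sum_{k\in\Z^d}\widehat f_k\, e(k\cdot x-tQ(k)),\qquad Q(k)=\sum_{i,j}\alpha_{ij}k_ik_j .
$$
Here $e(\theta)=e^{2\pi i\theta}$, and $\alpha$ is a positive definite symmetric matrix. For $N\geq2$, let $\St_p(N,T)$ be the smallest constant such that
$$
\int_0^T\!\!\int_{\T^d}|u|^p\,dx\,dt\leq \St_p(N,T)\,\|f\|_{L^2}^p\qquad\text{if }\operatorname{Supp}\widehat f\subset B(0,N).
$$
How large is $\St_p(N,T)$, and how does it depend on the arithmetic of $\alpha$?

\subsection{Background}
For $T=1$, the question goes back to Bourgain~\cite{B}. It was answered by Bourgain and Demeter~\cite{BD1}, whose theorem gives, for every positive definite $\alpha$,
\begin{equation}\label{BD}
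\St_{2+4/d}(N,T)\preceq T\qquad(T\geq1).
\end{equation}
(The sign $\preceq$ allows a factor $C_\epsilon N^\epsilon$.) For larger $p$ and $T$ the answer depends on the torus. Generic rectangular tori were studied by Deng, Germain and Guth~\cite{DGG}. For generic, that is almost every, positive definite $\alpha$, Deng, Germain, Guth and Rydin Myerson~\cite{DGGM} conjectured that
\begin{equation}\label{conj}
\St_p(N,T)\preceq N^{\frac{dp}2-d-2}+T\sum_{n=0}^dN^{n(\frac p2-n-2)}\qquad(T\geq1)
\end{equation}
for all $p\geq2$. Their results concern generic $\alpha$ in dimension $d=2$. They are \eqref{conj} for $p\geq8$ and, in the remaining range $4<p<8$,
\begin{equation}\label{old}
\St_p(N,T)\preceq N^{p-4}+TN^{\frac23(p-4)}.
\end{equation}

Two recent papers consider prescribed forms. Inami~\cite{I} obtains \eqref{conj} for $p\geq14$ when $Q(k)=(k_1+\omega k_2)^2$ and $\omega$ is algebraic of degree at least $3$. Yang~\cite{Y} studies which forms in four variables allow the unit time bound to persist up to a positive power of $N$, and characterizes them in the definite case.

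\subsection{Strichartz estimates on an arbitrary torus}
Let $\mathcal V_N$ be the set of subspaces of $\R^d$ spanned by integer vectors of length at most $N$, including $\{0\}$. For $V\in\mathcal V_N$, put
\begin{align*}
X_V&=\#\{k\in V\cap\Z^d:\ |k|\leq N\},\\
J_V&=\#\{Y\in\Sym_d(\Z):\ \operatorname{im}Y\subset V,\ |Y|\leq N^2,\ |\alpha\cdot Y|\leq 1/T\},
\end{align*}
where $\alpha\cdot Y=\sum\alpha_{ij}Y_{ij}$. Our main result is that these two lattice point counts determine the Strichartz constant.

\begin{thm}\label{main}
Let $d\geq1$ and $p\geq2d+4$. For every real symmetric matrix $\alpha$, all $N\geq2$, $T>0$ and $\epsilon>0$,
$$
\mathbf M_p\lesssim\St_p(N,T)\lesssim_\epsilon N^\epsilon\,\mathbf M_p,\qquad\text{where}\quad
\mathbf M_p=T\max_{V\in\mathcal V_N}J_V\,X_V^{\frac p2-\dim V-2}.
$$
The implicit constants do not depend on $\alpha$.
\end{thm}

The matrix $\alpha$ may even be indefinite or degenerate. On any two-dimensional torus, for $p\geq8$ and $T\geq1$, the theorem says that $\St_p(N,T)$ has size
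$$
T\big(N^{\frac p2-3}+J_{\R^2}\,N^{p-8}\big)
$$
up to subpolynomial factors. This identifies the exceptional set in the theorem of~\cite{DGGM}.

\begin{cor}\label{cor2d}
Let $d=2$, and let $\alpha$ be any real symmetric matrix. Then \eqref{conj} holds for all $p\geq8$ if and only if
\begin{equation}\label{D}
|\alpha\cdot Y|\gtrsim_\epsilon|Y|^{-2-\epsilon}\qquad\text{for all $\epsilon>0$ and all nonzero }Y\in\Sym_2(\Z).
\end{equation}
\end{cor}

By Schmidt's theorem~\cite{S}, condition \eqref{D} holds if $\alpha_{11},\alpha_{12},\alpha_{22}$ are algebraic and linearly independent over $\Q$. This covers explicit tori such as $Q(k)=\sqrt2k_1^2+2k_1k_2+\sqrt3k_2^2$, and also the forms of~\cite{I} mentioned above.

For generic tori of large dimension, the method goes far below the exponent $2d+4$.

\begin{thm}\label{generic}
Let $d\geq2$. For generic $\alpha$, the conjecture \eqref{conj} holds for every real
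$$
p\geq\min\big(2d+4,\ 10\sqrt d+4\big).
$$
\end{thm}

We do not settle the conjecture in full. In particular it remains open for $d=2$ and $4<p<8$, where we obtain the following.

\begin{thm}\label{low}
Let $d=2$, $4<p<8$ and $T\geq1$.
\begin{itemize}
\item[(i)] For generic $\alpha$, we have $\St_p(N,T)\preceq N^{p-4}+TN^{\frac35(p-4)}$.
\item[(ii)] For positive definite $\alpha$ satisfying \eqref{D}, we have $\St_p(N,T)\preceq T+TN^{\frac p2-3}+T^{2-\frac p4}N^{p-4}$.
\end{itemize}
\end{thm}

By (i), the conjecture holds for $T\leq N^{2(p-4)/5}$, whereas \eqref{old} gives it for $T\leq N^{(p-4)/3}$. By (ii), it also holds if $p\geq6$ and $T\geq N^{2(p-2)/(p-4)}$.

\subsubsection{The Weyl bound argument}
Theorem~\ref{low}(i) is proved by the level set method of~\cite{B,DGGM}, with the fourth moment of the Weyl sum replaced by the moment of order $2d+2$. This moment is controlled by the cusp of the space of symplectic lattices. That is the mechanism behind the bounds and tail estimates for theta sums in \cite{CF,MW,GMO}, and we claim no novelty for it.

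\subsubsection{The counting argument}
Expanding $|u|^{2s}$ leads to the quadratic Parsell--Vinogradov system
\begin{equation}\label{PV}
\sum_{i=1}^sk_i=\sum_{i=1}^sk_i',\qquad\sum_{i=1}^sk_ik_i^\top=\sum_{i=1}^sk_i'k_i'^\top .
\end{equation}
Sharp bounds for this system are known from decoupling~\cite{BD2,GZ,GOZZ}. As in~\cite{DGGM}, they transfer to $[0,T]$ at the price of a factor $J_{\R^d}$. But this price is then also paid by data living on proper subspaces, and for $p<4d+2$ such data dominate.

We show that, if $k_1,\dots,k_s$ span an affine space of dimension at least $s-2$, then \eqref{PV} has only $\preceq|S|^s$ solutions in any set $S\subset\Z^d\cap B(0,N)$. This cannot be read off from representation numbers. As Pall's formula~\cite{P} shows, these can be large, because a tuple may lie in many sublattices of finite index. We split the $s$ points into two groups instead. Typical points from the first group determine the sublattice up to $N^\epsilon$ choices. So do typical points from the second group, once the sums in \eqref{PV} are known. Multiplying the two resulting bounds gives an induction without loss.

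The degenerate tuples are removed by a broad--narrow argument in the manner of Bourgain and Guth~\cite{BG}. It is run on congruence classes, as in the $p$-adic approach to Vinogradov's mean value theorem (see~\cite{W}). The proofs of Theorems~\ref{main} and~\ref{generic} do not use decoupling.

\subsection{Notations and conventions}
\begin{itemize}
\item Implicit constants may depend on $d$ and $p$. They depend on $\alpha$ only where an assumption on $\alpha$ is made. Matrices carry the Euclidean norm, and $\|\theta\|$ is the distance from $\theta\in\R$ to $\Z$.
\item $\St_p(N,T)$ is nondecreasing and subadditive in $T$. By Galilean invariance and the triangle inequality, $\St_p(CN,T)\lesssim_C\St_p(N/2,T)$.
\item If $\Omega$ is a symmetric convex body and $L$ a lattice, any translate of $C\Omega$ contains $\lesssim_C\#(\Omega\cap L)$ points of $L$. We use this without comment.
\item For generic $\alpha$, it suffices by the second item to consider dyadic $N$ and dyadic $1\leq T\leq N^C$. We let $\alpha$ range over a fixed compact set $\mathcal A$ of positive definite matrices. Suppose that $F(\alpha)\geq0$ depends on $N$ and on parameters taking $(\log N)^{O(1)}$ values, and that $\int_{\mathcal A}F\preceq B$. Then $F\preceq B$ generically, by Markov's inequality and the Borel--Cantelli lemma.
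\end{itemize}

\section{The lower bound}\label{sec:lower}

We prove that $\St_p(N,T)\gtrsim\mathbf M_p$; this holds for all $p\geq2$. Let $V\in\mathcal V_N$ have dimension $n$. By Minkowski's reduction theory, $V\cap\Z^d$ has a basis $v_1,\dots,v_n$ such that $|v_i|\lesssim N$ and $|\sum m_iv_i|\sim\sum|m_i||v_i|$ for all real $m_i$. Put $M_i=N/|v_i|\gtrsim1$. The integer symmetric matrices with image in $V$ are the matrices $Y=\sum y_{ij}v_iv_j^\top$ with $(y_{ij})\in\Sym_n(\Z)$, and
\begin{equation}\label{reduced}
X_V\sim\prod_iM_i,\qquad |Y|\sim N^2\sum_{i\leq j}\frac{|y_{ij}|}{M_iM_j},\qquad\prod_{i\leq j}M_iM_j\sim X_V^{n+1}.
\end{equation}
Write $Q(\sum m_iv_i)=\sum_{i\leq j}\theta_{ij}m_im_j$, so that $\alpha\cdot Y=\sum_{i\leq j}\theta_{ij}y_{ij}$. For a small constant $c$, let
$$
I=\{t\in[0,T]:\ \|t\theta_{ij}\|\leq c/(M_iM_j)\text{ for all }i\leq j\}.
$$
Take a smooth even $\phi\geq0$ supported in $[-c,c]$, with $\widehat\phi\geq0$ everywhere and $\widehat\phi\geq1$ on a large interval $[-C,C]$. By Poisson summation,
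\begin{align*}
J_V&\leq\sum_y\widehat\phi\Big(T\sum_{i\leq j}\theta_{ij}y_{ij}\Big)\prod_{i\leq j}\widehat\phi\Big(\frac{y_{ij}}{M_iM_j}\Big)\\
&=\frac1T\int\phi\Big(\frac tT\Big)\prod_{i\leq j}\Big(M_iM_j\sum_{w\in\Z}\phi\big(M_iM_j(t\theta_{ij}+w)\big)\Big)dt\lesssim\frac{X_V^{n+1}|I|}T .
\end{align*}
Let $\widehat f$ be the characteristic function of $\{\sum m_iv_i:m_i\in\Z,\ |m_i|\leq M_i\}$, a subset of $B(0,CN)$. Then $\|f\|_{L^2}^2\sim X_V$. Moreover $|u(t,x)|\gtrsim X_V$ if $t\in I$ and $\|v_i\cdot x\|\leq c/M_i$ for all $i$. These $x$ form a set of measure $\sim1/X_V$. Hence
$$
\St_p(N,T)\gtrsim X_V^{\frac p2-1}|I|\gtrsim TJ_VX_V^{\frac p2-n-2}.
$$

\section{Weyl sum estimates}

\subsection{Statement of the results}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Set
$$
K_N(t,x)=\sum_{k\in\Z^d}\chi(k/N)\,e(k\cdot x-tQ(k)).
$$

\begin{prop}\label{weyl}
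For $\alpha\in\mathcal A$ and $0<|t|\leq1/N$, we have $|K_N(t,x)|\lesssim|t|^{-d/2}$. Generically,
$$
\int_{1/N}^T\sup_x|K_N(t,x)|^{2d+2}\,dt\preceq TN^{d(d+1)}.
$$
\end{prop}

We deduce this from the following lemma, proved afterwards. For $A\in\Sym_d(\R)$ let
$$
\mathcal N_N(A)=\#\{(v,w)\in\Z^{2d}:\ |v|\leq N,\ |Av+w|\leq1/N\}.
$$

\begin{lem}\label{cusp}
If $0<\sigma<d+1$, then $\int_{\Sym_d(\R/\Z)}\mathcal N_N(A)^\sigma\,dA\lesssim_\sigma1$, uniformly in $N\geq1$.
\end{lem}

\subsection{Proof of Proposition~\ref{weyl}}
Weyl differencing and Poisson summation give
$$
|K_N(t,x)|^2\lesssim N^d\sum_{|v|\leq4N}\ \sum_{w\in\Z^d}\big(1+N|2t\alpha v+w|\big)^{-d-1}\lesssim N^d\,\mathcal N_N(2t\alpha).
$$
If $|t|\leq1/N$, the last count involves $O(1)$ values of $w$, each with $O((N|t|)^{-d})$ values of $v$. This gives the first assertion.

If $1/N\leq t\leq1$, the pairs counted satisfy $|w|\lesssim tN$ and $|(2t\alpha)^{-1}w+v|\lesssim1/(tN)$. Thus $\mathcal N_N(2t\alpha)\lesssim\mathcal N_{tN}((2t\alpha)^{-1})$. As $\alpha$ ranges over $\mathcal A$, the matrices $(2t\alpha)^{-1}$ for $t\leq1$, and $2t\alpha$ for $t\geq1$, have uniformly bounded densities modulo $\Sym_d(\Z)$. Lemma~\ref{cusp} and the trivial bound $\mathcal N_N\lesssim N^d$ therefore give
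$$
\int_{\mathcal A}\sup_x|K_N(t,x)|^{2d+2}\,d\alpha\preceq N^{d(d+1)}\qquad(t\geq1/N).
$$
We conclude by integrating in $t$ and applying Borel--Cantelli.

\subsection{Proof of Lemma~\ref{cusp}}
Let $G=\operatorname{Sp}_{2d}(\R)$ and $\Gamma=\operatorname{Sp}_{2d}(\Z)$. Let $\mathcal N(g)$ be the number of points of $g\Z^{2d}$ in $B(0,2)$. It changes by a bounded factor when $g$ is multiplied on the left by an element of a fixed compact set.

By reduction theory~\cite{Bo}, $G/\Gamma$ is covered by a Siegel set. Up to a bounded left factor, its elements are the matrices $\operatorname{diag}(a_1^{-1},\dots,a_d^{-1},a_1,\dots,a_d)$ with $a_1\gtrsim\dots\gtrsim a_d\gtrsim1$, and Haar measure projects to a multiple of $\prod a_i^{-2(d+1-i)}da_i/a_i$. On this set $\mathcal N\sim a_1\cdots a_d$. Since
$$
r\sigma<r(2d+1-r)=\sum_{i\leq r}2(d+1-i)\qquad(1\leq r\leq d),
$$
we get $\int_{G/\Gamma}\mathcal N^\sigma<\infty$.

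We now use Margulis' thickening. Put $n_A(v,w)=(v,Av+w)$ and $g_N(v,w)=(v/N,Nw)$. Let $U$ be a compact neighbourhood of the identity in the stabilizer of $\{w=0\}$ in $G$. The sets $g_NUg_N^{-1}$, $N\geq1$, lie in a fixed compact set. Hence $\mathcal N_N(A)\lesssim\mathcal N(g_Nhn_A)$ for $h\in U$. The products $hn_A$, with $h\in U$ and $A$ in the unit cube, form a compact subset of $G$ on which Haar measure is comparable to $dh\,dA$. Therefore
$$
\int\mathcal N_N(A)^\sigma\,dA\lesssim\int_{G/\Gamma}\mathcal N(g_Ng)^\sigma\,dg=\int_{G/\Gamma}\mathcal N(g)^\sigma\,dg.
$$

\section{From Weyl sum estimates to Strichartz estimates}

In this section $\alpha$ is generic, $\|f\|_{L^2}=1$ and $\operatorname{Supp}\widehat f\subset B(0,N)$.

\step{Step 1: level sets.}
Let $E\subset[0,T]\times\T^d$ be the set where $|u|>\lambda$, let $E_t$ be its slices, and let $g=\mathbf 1_Eu/|u|$. By the Cauchy--Schwarz inequality in $k$,
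$$
\lambda^2|E|^2\leq\Big|\iint u\bar g\Big|^2\leq\iint\big\langle K_N(t-t')*g(t'),g(t)\big\rangle\,dt\,dt'.
$$
Let $\Sigma$ be the set of $t\in[-T,T]$ with $\sup_x|K_N(t,x)|>\lambda^2/2$. If $t-t'\notin\Sigma$, the last integrand is at most $\frac12\lambda^2|E_t||E_{t'}|$ in modulus. By Plancherel's theorem, it is always at most $\frac12(|E_t|+|E_{t'}|)$. With Proposition~\ref{weyl}, this gives
$$
|E|\leq2\lambda^{-2}|\Sigma|\preceq\lambda^{-2-\frac4d}+TN^{d(d+1)}\lambda^{-4d-6}.
$$
Since $|u|\lesssim N^{d/2}$, it follows that, for $2+\frac4d\leq p\leq4d+6$ and $\lambda\geq1$,
\begin{equation}\label{large}
\iint_{|u|>\lambda}|u|^p\preceq N^{\frac{dp}2-d-2}+TN^{d(d+1)}\lambda^{p-4d-6}.
\end{equation}

\step{Step 2: proof of Theorem~\ref{low}(i).}
Let $d=2$ and $\lambda=N^{3/5}$. The last term of \eqref{large} is then $T\lambda^{p-4}$. By \eqref{BD}, the set where $|u|\leq\lambda$ also contributes $\preceq T\lambda^{p-4}$.

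\section{The counting argument: nondegenerate solutions}

\subsection{Statement of the result}
We regard a tuple $Z=(z_1,\dots,z_s)$ of vectors of $\Z^\nu$ as a $\nu\times s$ matrix, so that $ZZ^\top=\sum z_iz_i^\top$. For a set $\mathcal Z$ of tuples, let
$$
\mathcal E(\mathcal Z)=\#\{(Z,Z')\in\mathcal Z^2:\ ZZ^\top=Z'Z'^\top\}.
$$
The quantity $\mathcal E^{1/2}$ is subadditive under unions. In this section, constants depend on $\nu$, $s$ and $\epsilon$, except that those in exponents $O(\epsilon)$ and $O(1)$ do not depend on $\epsilon$.

\begin{prop}\label{count}
Let $s\geq2$, $R\geq1$ and $S_1,\dots,S_s\subset\Z^\nu\cap B(0,R)$. If $\mathcal Z\subset S_1\times\dots\times S_s$ consists of matrices of rank at least $s-1$, then
\begin{equation}\label{energy}
\mathcal E(\mathcal Z)\lesssim_\epsilon R^\epsilon\,|S_1|\cdots|S_s|\qquad\text{for every }\epsilon>0.
\end{equation}
\end{prop}

For a function $a$ on $\Z^\nu\cap B(0,R)$, it follows that
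\begin{equation}\label{weighted}
\sum_Y\Big(\sum_{\substack{ZZ^\top=Y\\ \operatorname{rank}Z\geq s-1}}|a(z_1)\cdots a(z_s)|\Big)^2\lesssim_\epsilon R^\epsilon\|a\|_{\ell^2}^{2s}.
\end{equation}
Indeed, we may raise all values of $|a|$ to at least $R^{-\nu}\|a\|_{\ell^2}$, and then split into $O(\log2R)$ dyadic level sets.

\subsection{Preliminaries}
We may assume that $R$ is large and $\epsilon$ is small. We may also assume that
$$
s=\nu+1.
$$
To see this, apply an integer linear map $\Z^\nu\to\Z^{s-1}$ which is injective on $\bigcup S_i$ and sends each $Z\in\mathcal Z$ to a matrix of rank $s-1$. These conditions ask that $R^{O(1)}$ nonzero polynomials of bounded degree in the entries of the map do not vanish. They can thus be met with entries of size $R^{O(1)}$. Such a map does not decrease $\mathcal E$.

Let $0\leq b<\nu$ and $q\geq2$. A lattice $\Lambda$ has \emph{type} $(b,q)$ if it has a basis
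\begin{equation}\label{basis}
B=(e_1,\dots,e_b,qe_{b+1},\dots,qe_\nu),
\end{equation}
where $e_1,\dots,e_\nu$ is a basis of $\Z^\nu$. Put $M=\binom\nu b$ and $\omega=e_1\wedge\dots\wedge e_b\in\bigwedge^b\Z^\nu=\Z^M$. Then
$$
\Lambda=\{z\in\Z^\nu:\ z\wedge\omega\equiv0\bmod q\}.
$$
So $\Lambda$ is determined by $q$ and the point $[\omega]\in\mathbb P^{M-1}(\Z/q\Z)$. If $g\mid q$ and $[\omega]$ is known modulo $q/g$, at most $g^M$ possibilities remain.

We call $\Lambda$ \emph{adapted} to $Z$ if, for some basis \eqref{basis} and some ordering of the columns of $Z$, we have $Z=BZ^*$, where $Z^*$ is an integer matrix whose leading minors of orders $b$ and $b+1$ are prime to $q$. (A minor of order $0$ equals $1$.) In that case $q$ divides $z_1\wedge\dots\wedge z_{b+1}\neq0$, and so $q\leq R^{\nu}$.

Let $\mathcal D_0$ be the set of $Z$ whose columns generate $\Z^\nu$. Let $\mathcal D_h$ consist of $\mathcal D_{h-1}$ and of those $Z$ which have an adapted lattice with $Z^*\in\mathcal D_{h-1}$. These sets are invariant under $GL_\nu(\Z)$ and under permutations of the columns.

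\begin{lem}\label{depth}
Every integer $\nu\times s$ matrix of rank $\nu$ belongs to $\mathcal D_h$ with $h=\nu\cdot s!$.
\end{lem}

\begin{proof}
By the Smith normal form, after a change of basis $Z=\operatorname{diag}(f_1,\dots,f_\nu)W$, with $W\in\mathcal D_0$ and $f_1\mid\dots\mid f_\nu$. Suppose that $f_1=\dots=f_b=1<f_{b+1}$. The rows of $W$ are independent modulo any prime $\ell$. So, for some ordering of the columns, the leading minors of $W$ of orders $b$ and $b+1$ are prime to $\ell$.

Fix an ordering which works for at least one prime factor of $f_{b+1}$. Let $q$ be the largest divisor of $f_{b+1}$ composed of primes for which it works. Then \eqref{basis} is adapted to $Z$, with
$$
Z^*=\operatorname{diag}(1,\dots,1,f_{b+1}/q,\dots,f_\nu/q)\,W.
$$
After at most $s!$ such steps $f_{b+1}=1$, and we pass to a larger value of $b$.
\end{proof}

We need three more lemmas, whose proofs are postponed to Section~\ref{sec:aux}. The first is a classical gluing argument for primitive representations.

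\begin{lem}\label{primitive}
For a positive definite $Y$, there are $O((\det Y)^\epsilon)$ matrices $Z\in\mathcal D_0$ with $ZZ^\top=Y$.
\end{lem}

\begin{lem}\label{regular}
Every subset of $\Z^\nu\cap B(0,R)$ can be partitioned into at most $R^\epsilon$ sets $P$ with the following property. Let $z^0\in P$ and $1\leq q\leq R^{\nu+1}$, and let $F$ be a polynomial of degree at most $2\nu$ which takes integer values on $P$. Then
$$
\gcd(F(z),q)\leq R^\epsilon\gcd(F(z^0),q)
$$
for all but at most $|P|/(4s)$ points $z\in P$.
\end{lem}

We call such sets \emph{regular}. Replacing one column at a time, we obtain:
\begin{itemize}
\item[$(*)$] Let $P_1,\dots,P_s$ be regular, let $q\leq R^{\nu+1}$, and let $F$ be a polynomial of degree at most $2\nu$ which takes integer values on $P_1\times\dots\times P_s$. If $F$ is prime to $q$ at one point of this product, then $\gcd(F,q)\leq R^{s\epsilon}$ on at least three quarters of it.
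\end{itemize}

\begin{lem}\label{rigid}
Let $Y=BGB^\top$, with $B$ as in \eqref{basis} and $G\in\Sym_\nu(\Z)$. Let $\Delta$ be the leading minor of $G$ of order $b+1$, and let $g=\gcd(\Delta,q)$. Then there are $O(q^\epsilon g^M)$ lattices of type $(b,q)$ with a basis $B'$ such that $Y\in B'\Sym_\nu(\Z)B'^\top$.
\end{lem}

\subsection{Main argument}
By Lemma~\ref{depth}, it suffices to prove \eqref{energy} for $\mathcal Z\subset\mathcal D_h$, by induction on $h$. The case $h=0$ follows from Lemma~\ref{primitive}. Let $h\geq1$.

\step{Step 1: decomposition into boxes.}
By the induction hypothesis we may discard $\mathcal Z\cap\mathcal D_{h-1}$. For each remaining $Z$, choose an adapted lattice $\Lambda(Z)$ with $Z^*\in\mathcal D_{h-1}$. After splitting into $O(1)$ cases and relabelling the $S_i$, we may assume that $b$ is the same for all $Z$, and that the ordering of the columns is the natural one. The modulus $q$ may still depend on $Z$.

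For each $\Lambda$ and $i$, partition $S_i\cap\Lambda$ into regular sets. The \emph{box} of $Z$ is
$$
\beta=(\Lambda(Z),P_1,\dots,P_s),
$$
where $P_i$ is the part of $S_i\cap\Lambda(Z)$ containing $z_i$. Each lattice occurs in at most $R^{s\epsilon}$ boxes. At the cost of a power of $\log R$, we may assume that $|P_i|\sim\mu_i$ for fixed numbers $\mu_1,\dots,\mu_s$.

Let $\mathcal Z_\beta$ be the set of $Z\in\mathcal Z$ with box $\beta$. We only consider boxes for which it is nonempty. The lattice $\Lambda$ has a basis with entries at most $q$, and in this basis the points of $P_i$ have coordinates of size $R^{O(1)}$. By the induction hypothesis,
\begin{equation}\label{onebox}
\mathcal E(\mathcal Z_\beta)\lesssim R^\epsilon\mu_1\cdots\mu_s.
\end{equation}

\step{Step 2: the number of boxes.}
We claim that
\begin{equation}\label{allboxes}
\#\{\beta\}\lesssim R^{O(\epsilon)}\prod_{i\leq b+1}\frac{|S_i|}{\mu_i}.
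\end{equation}
Given $\beta$, fix $Z^0\in\mathcal Z_\beta$ and a basis \eqref{basis} which shows that $\Lambda$ is adapted to $Z^0$. For $z_i\in P_i$, let $\kappa$ be the leading minor of order $b$ of $B^{-1}(z_1,\dots,z_b)$. Then
\begin{equation}\label{wedges}
z_1\wedge\dots\wedge z_b\equiv\kappa\omega,\qquad z_1\wedge\dots\wedge z_{b+1}\equiv0\pmod q.
\end{equation}
Call $(z_1,\dots,z_{b+1})\in P_1\times\dots\times P_{b+1}$ good for $\beta$ if $\gcd(\kappa,q)\leq R^{s\epsilon}$ and $z_1\wedge\dots\wedge z_{b+1}\neq0$.

At least half of these tuples are good. The first condition follows from $(*)$, since $\kappa$ is prime to $q$ at $Z^0$. For the second, take a standard coordinate of $z_1\wedge\dots\wedge z_{b+1}$ which is nonzero at $Z^0$. Its value there is at most $R^\nu$, so some prime in $[R,2R]$ does not divide it. Apply $(*)$ with this prime as the modulus.

Conversely, let a tuple in $S_1\times\dots\times S_{b+1}$ be given, and consider the boxes for which it is good. By the second congruence in \eqref{wedges} and the divisor bound, there are $R^{O(\epsilon)}$ choices for $q$ and $g=\gcd(\kappa,q)$. The first congruence, divided by $g$, determines $[\omega]$ modulo $q/g$. This leaves $R^{O(\epsilon)}$ lattices, and hence $R^{O(\epsilon)}$ boxes. Double counting gives \eqref{allboxes}.

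\step{Step 3: the number of boxes representing a given matrix.}
We claim that, for every $Y$,
\begin{equation}\label{someboxes}
\#\{\beta:\ ZZ^\top=Y\text{ for some }Z\in\mathcal Z_\beta\}\lesssim R^{O(\epsilon)}\prod_{i\geq b+2}\frac{|S_i|}{\mu_i}.
\end{equation}
For such a box $q$ divides $\det Y$, a nonzero integer of size $R^{O(1)}$. We may therefore fix $q$. Take $Z^0\in\mathcal Z_\beta$ with $Z^0(Z^0)^\top=Y$, and a corresponding basis \eqref{basis}. For $z_i\in P_i$, $i\geq b+2$, write
$$
Y'=Y-\sum_{i\geq b+2}z_iz_i^\top=BGB^\top,\qquad G\in\Sym_\nu(\Z).
$$
The leading minor $\Delta$ of $G$ of order $b+1$ is a polynomial of degree at most $2\nu$ in $(z_{b+2},\dots,z_s)$. At $Z^0$ we have $Y'=\sum_{i\leq b+1}z_i^0(z_i^0)^\top$. There $\Delta$ is the square of the leading minor of order $b+1$ of $B^{-1}Z^0$, and so is prime to $q$. By $(*)$, three quarters of the tuples $(z_{b+2},\dots,z_s)$ satisfy $\gcd(\Delta,q)\leq R^{s\epsilon}$. Call these good for $\beta$.

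A tuple in $S_{b+2}\times\dots\times S_s$ determines $Y'$. By Lemma~\ref{rigid} applied to $Y'$, it is good for at most $R^{O(\epsilon)}$ boxes. Double counting gives \eqref{someboxes}.

\step{Step 4: conclusion.}
By the Cauchy--Schwarz inequality, $\mathcal E(\mathcal Z)$ is at most $\sum_\beta\mathcal E(\mathcal Z_\beta)$ times the maximum over $Y$ of the left-hand side of \eqref{someboxes}. Multiplying \eqref{onebox}, \eqref{allboxes} and \eqref{someboxes}, the $\mu_i$ cancel, and we obtain $\mathcal E(\mathcal Z)\lesssim R^{O(\epsilon)}\prod|S_i|$. This proves Proposition~\ref{count}.

\subsection{Auxiliary lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{primitive}]
Put $D=\det Y$, and let $c\in\Z^s$ be the vector of signed maximal minors of $Z$. It is primitive, it generates $\ker Z$, and $|c|^2=D$. For $x,x'\in\Z^s$,
\begin{equation}\label{isom}
x\cdot x'=(Zx)^\top Y^{-1}(Zx')+\frac{(c\cdot x)(c\cdot x')}D.
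\end{equation}
The formula $\psi(Zx)=c\cdot x$ defines a surjective homomorphism $\psi:\Z^\nu\to\Z/D\Z$. By \eqref{isom},
$$
\psi(y)\psi(y')\equiv-y^\top(DY^{-1})y'\pmod D .
$$
Let $\psi'$ come from another solution, and choose $y'$ with $\psi(y')=1$. Then $\psi=\psi'(y')\psi'$ and $\psi'(y')^2=1$. So there are $O(D^\epsilon)$ possibilities for $\psi$.

By \eqref{isom}, the map $x\mapsto(Zx,c\cdot x)$ is an isometry from $\Z^s$ onto the lattice $\{(y,j):j\equiv\psi(y)\bmod D\}$, equipped with the form $y^\top Y^{-1}y+j^2/D$. Two solutions with the same $\psi$ thus differ by one of the $2^ss!$ isometries of $\Z^s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{regular}]
We use the familiar device of extracting a non-concentrated subset by maximizing a weighted cardinality. For a nonempty set $P$, let $L_P$ be the lattice generated by the vectors of monomials $(z^\gamma)_{|\gamma|\leq2\nu}$, $z\in P$. Its covolume in its span lies in $[1,R^C]$. Put
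$$
\Psi(P)=\operatorname{covol}(L_P)\,R^{-(C+1)\operatorname{rank}L_P}.
$$
For $\emptyset\neq P'\subset P$, we have
$$
\min(R,[L_P:L_{P'}])\leq\Psi(P')/\Psi(P)\leq R^{C'},
$$
where $C$ and $C'$ depend only on $\nu$.

Let $\delta=\epsilon/(2C')$. Given a nonempty set $S$, choose $P\subset S$ maximizing $|P|\Psi(P)^\delta$. Then $|P|\geq R^{-\epsilon/2}|S|$. Removing $P$ and repeating, we exhaust $S$ in $O(R^{\epsilon/2}\log R)$ steps.

It remains to check that $P$ is regular. Let $g\mid q$ with $g>R^\epsilon\gcd(F(z^0),q)$, and let $P'=\{z\in P:g\mid F(z)\}$. The polynomial $F$ induces a homomorphism $L_P\to\Z/g\Z$. It vanishes on $L_{P'}$, and its image has more than $R^\epsilon$ elements. By maximality, $|P'|\leq R^{-\epsilon\delta}|P|$. Summing over $g$ with the divisor bound finishes the proof, as $R$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rigid}]
We may assume $b\geq1$. Put $I_0=\{1,\dots,b\}$. The columns of $\bigwedge^bB$ are the vectors $q^{\#(I\setminus I_0)}e_I$, where $\#I=b$ and $e_I=\bigwedge_{i\in I}e_i$. Writing $G_{I,I'}$ for the minors of $G$, we find
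\begin{equation}\label{compound}
\textstyle\bigwedge^bY\equiv\kappa\,\omega\omega^\top+q(\omega\eta^\top+\eta\omega^\top)\pmod{q^2},
\end{equation}
where
$$
\kappa=G_{I_0,I_0},\qquad\eta=\sum_{\#(I\setminus I_0)=1}G_{I_0,I}\,e_I.
$$
Expanding $\Delta$ along its last row shows that it is an integer combination of $\kappa$ and the coordinates of $\eta$. Put $\zeta=\kappa\omega+2q\eta$.

Let $\omega'$ be the vector attached to another lattice as in the statement. Denote by a bar the projection onto the free module $\Z^M/\Z\omega'$. By the analogue of \eqref{compound} for $\omega'$, the projection of $\bigwedge^bY$ vanishes modulo $q^2$. By \eqref{compound}, so does the product of the two linear forms with coefficient vectors $\bar\omega$ and $\bar\zeta$.

Fix a prime $\ell\mid q$. Let $v$ be the $\ell$-adic valuation, extended to vectors as the minimum over the coordinates. Put $\tau=v(q)$ and $\gamma=v(2g)$. By Gauss's lemma,
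\begin{equation}\label{gauss}
v(\bar\omega)+v(\bar\zeta)\geq2\tau.
\end{equation}
We claim that, if $\gamma<\tau$, there are at most two possibilities for $[\omega']$ modulo $\ell^{\tau-\gamma}$.

If $v(\bar\omega)\geq\tau-\gamma$, then $[\omega']=[\omega]$ modulo $\ell^{\tau-\gamma}$. Suppose instead that $v(\bar\omega)<\tau-\gamma$. Then $v(\bar\zeta)>\tau$ by \eqref{gauss}, so $v(\kappa)+v(\bar\omega)\geq\tau$, and so $v(\kappa)>\gamma$. As $v(2\Delta)=\gamma$, this forces $v(2\eta)\leq\gamma$. In particular $\zeta\neq0$; write $\zeta=\ell^a\zeta_0$ with $v(\zeta_0)=0$. Since $\omega\wedge\zeta=2q\,\omega\wedge\eta$ in $\bigwedge^2\Z^M$,
$$
\min\big(v(\bar\omega),v(\bar\zeta_0)\big)\leq v(\omega\wedge\zeta_0)\leq\tau+\gamma-a .
$$
The sum of these two valuations is at least $2\tau-a$, so the larger is at least $\tau-\gamma$. It must be $v(\bar\zeta_0)$. Hence $[\omega']=[\zeta_0]$ modulo $\ell^{\tau-\gamma}$, which proves the claim.

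Whether or not $\gamma<\tau$, there are thus at most $2\ell^{\gamma M}$ possibilities for $[\omega']$ modulo $\ell^\tau$. The product over $\ell\mid q$ is $O(q^\epsilon g^M)$.
\end{proof}

\section{From the counting argument to Strichartz estimates: $p\geq2d+4$}

\subsection{The broad part}
Fix an integer $m\geq1$ and a prime $\ell$. Let $f\neq0$ have Fourier support $S\subset B(0,N/2)$. Let $L$ be the lattice generated by $S-S$, let $n$ be its rank, and let $V\in\mathcal V_N$ be its span. The set $S$ lies in a coset of $L$, whose classes modulo $\ell L$ form an affine space of dimension $n$ over $\mathbb F_\ell$. For a class or a set of classes $E$, let $f_E$ and $u_E$ be the corresponding parts of $f$ and $u$.

A class $r$ is \emph{significant} at $(t,x)$ if $|u_r(t,x)|\geq|u(t,x)|/(2\ell^d)$. Let $\Br(f)$ be the set of points of $[0,T]\times\T^d$ at which the significant classes span an affine subspace of dimension at least $\min(m,n)$.

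Put $s=\min(m,n)+2$. Let $H$ be the largest number of distinct matrices $Y=\sum_{i=1}^sk_ik_i^\top$, with $k_i\in S$, for which $\sum k_i$ has a prescribed value $a$ and $\alpha\cdot Y$ lies in a prescribed interval of length $1/T$. Note the identity
\begin{equation}\label{centred}
sY-aa^\top=\sum_{i<j}(k_i-k_j)(k_i-k_j)^\top.
\end{equation}

\begin{lem}\label{broad}
With constants depending on $\ell$,
\begin{equation}\label{broad1}
\iint_{\Br(f)}|u|^{2s}\preceq TH\,\|f\|_{L^2}^{2s}.
\end{equation}
If $n\leq m$ and $p\geq2n+4$, then
\begin{equation}\label{broad2}
\iint_{\Br(f)}|u|^p\preceq TJ_VX_V^{\frac p2-n-2}\|f\|_{L^2}^p.
\end{equation}
\end{lem}

\begin{proof}
At a point of $\Br(f)$ we have $|u|^s\lesssim|u_{r_1}\cdots u_{r_s}|$, for some affinely independent classes $r_1,\dots,r_{s-1}$ and $r_s=r_1$. There are $O_\ell(1)$ choices of these classes. Fix one, and write
$$
u_{r_1}\cdots u_{r_s}=\sum_{a,Y}c(a,Y)\,e(a\cdot x-t\,\alpha\cdot Y).
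$$
Points chosen in $r_1,\dots,r_{s-1}$ are affinely independent over $\Q$. So, if $k_i\in r_i$, the matrix $Z$ with columns $(1,k_i)$ has rank at least $s-1$. Since $ZZ^\top$ records exactly the pair $(a,Y)$, estimate \eqref{weighted} gives $\sum|c(a,Y)|^2\preceq\|f\|_{L^2}^{2s}$.

Majorize $\mathbf 1_{[0,T]}$ by a function with integral $O(T)$ and Fourier support in $[-1/T,1/T]$. This gives
$$
\int_0^T\!\!\int_{\T^d}|u_{r_1}\cdots u_{r_s}|^2\lesssim T\sum_a\ \sum_{|\alpha\cdot(Y-Y')|\leq1/T}|c(a,Y)||c(a,Y')|\lesssim TH\sum|c(a,Y)|^2,
$$
and \eqref{broad1} follows.

The matrices \eqref{centred} have image in $V$ and norm $O(N^2)$, so $H\lesssim J_V$. Also $|u|^2\leq|S|\|f\|_{L^2}^2\leq X_V\|f\|_{L^2}^2$. Hence \eqref{broad1}, with $s=n+2$, implies \eqref{broad2}.
\end{proof}

\subsection{Reduction to the broad part}

\begin{prop}\label{reduction}
Let $p\geq2m$ and $\epsilon>0$, and let $\ell$ be large in terms of $d,p,\epsilon$. Suppose that $\iint_{\Br(f)}|u|^p\leq A\|f\|_{L^2}^p$ for all $f\neq0$ with Fourier support in $B(0,N/2)$. Then $\St_p(N,T)\lesssim_\ell N^\epsilon A$.
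\end{prop}

\begin{proof}
Normalize $\|f\|_{L^2}=1$, so that $w(E)=\|f_E\|_{L^2}^2$ is a probability measure on the classes. A \emph{flat} is a nonempty affine subspace of the space of classes. There are at most $\ell^{d(d+1)}$ flats.

\step{Step 1: the core of a flat.}
Given a flat $\Pi$, start with $E=\Pi$. As long as $w(E)>\ell^{-d(d+1)}$ and some flat $\Pi'\subsetneq\Pi$ has $w(E\cap\Pi')>w(E)/2$, replace $E$ by $E\setminus\Pi'$. The process stops after $O(\log\ell)$ steps, at a set which we call $\Pi^\circ$.

If $w(\Pi^\circ)>\ell^{-d(d+1)}$, no proper subflat carries more than half of the mass of $\Pi^\circ$. Then $\dim\Pi+1$ independent classes with law $w$ span $\Pi$ with probability $\gtrsim w(\Pi^\circ)^{\dim\Pi+1}$. For distinct flats of the same dimension these events are disjoint. Since $p/2\geq m$, we deduce that
\begin{equation}\label{cores}
\sum_{\dim\Pi<m}w(\Pi^\circ)^{p/2}\lesssim1,
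\end{equation}
uniformly in $\ell$.

\step{Step 2: expansion in cores.}
The characteristic function of a union of $h$ flats $\Pi_i$ of dimension at most $j$ is a signed sum of $O(h^{j+1})$ characteristic functions of flats inside the union. Indeed, we may assume that no $\Pi_i$ contains another. We then write the function as
$$
\sum_i\Big(\mathbf 1_{\Pi_i}-\mathbf 1_{\bigcup_{i'<i}(\Pi_i\cap\Pi_{i'})}\Big)
$$
and use induction on $j$. Apply this to $\Pi\setminus\Pi^\circ$. By induction on $\dim\Pi$, we find that $\mathbf 1_\Pi$ is a signed sum of $(\log\ell)^{O(1)}$ functions $\mathbf 1_{(\Pi')^\circ}$ with $\Pi'\subset\Pi$.

\step{Step 3: iteration.}
Outside $\Br(f)$, the significant classes lie in a flat $\Pi$ of dimension less than $\min(m,n)$, and $|u|\leq2|u_\Pi|$. By Step 2,
$$
|u|^p\leq(\log\ell)^{O(1)}\sum_{\dim\Pi<\min(m,n)}|u_{\Pi^\circ}|^p\qquad\text{outside }\Br(f).
$$
Let $\mathcal R(f)=\|u\|_{L^p([0,T]\times\T^d)}^p/\|f\|_{L^2}^p$, with $\mathcal R(0)=0$. By \eqref{cores},
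$$
\mathcal R(f)\leq A+(\log\ell)^{C}\max_{\dim\Pi<n}\mathcal R(f_{\Pi^\circ}),\qquad C=C(d,p),
$$
and the last term is absent if $n=0$.

The lattice attached to $f_{\Pi^\circ}$ lies in a subgroup of index $\ell$ of $L$. So either it has smaller rank than $L$, or its covolume is at least $\ell$ times larger. All these covolumes lie in $[1,N^d]$. The iteration therefore ends after at most $d(1+d\log N/\log\ell)$ steps, and
$$
\mathcal R(f)\leq A\big(2(\log\ell)^C\big)^{d(1+d\log N/\log\ell)}\lesssim_\ell N^\epsilon A
$$
if $\ell$ is large. Finally, recall that $\St_p(N,T)\lesssim\St_p(N/2,T)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Take $m=d$. By \eqref{broad2}, Proposition~\ref{reduction} applies with $A\preceq\mathbf M_p$, which gives the upper bound. The lower bound was proved in Section~\ref{sec:lower}. None of the constants depends on $\alpha$.

\section{Two-dimensional tori}

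\subsection{Proof of Corollary~\ref{cor2d}}
Assume \eqref{D}, and let $T\geq1$. The matrices counted by $J_{\R^2}$ lie within $O(1)$ of the plane $\alpha\cdot Y=0$, and their mutual distances are $\gtrsim T^{1/(2+\epsilon)}$. Hence $J_{\R^2}\lesssim1+N^4T^{-2/(2+\epsilon)}$ for every $\epsilon>0$, and so
\begin{equation}\label{J2}
TJ_{\R^2}\preceq T+N^4.
\end{equation}
If $V$ is spanned by a primitive vector $v$, then \eqref{D} with $Y=vv^\top$ gives $TJ_V\preceq T+|v|^4$, while $X_V\sim N/|v|$. For $p\geq8$ we obtain
$$
\mathbf M_p\preceq N^{p-4}+TN^{\frac p2-3}+TN^{p-8},
$$
which is \eqref{conj}.

If \eqref{D} fails, there are $\eta>0$ and arbitrarily large $Y$ with $|\alpha\cdot Y|\leq|Y|^{-2-3\eta}$. Take $N^2=|Y|^{1+\eta}$ and $T=N^4$. The multiples of $Y$ show that $J_{\R^2}\geq|Y|^\eta$. Thus $\St_{10}(N,T)\gtrsim|Y|^\eta N^6$, whereas \eqref{conj} would give $\St_{10}(N,T)\preceq N^6$.

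\subsection{Proof of Theorem~\ref{low}(ii)}
We use Proposition~\ref{reduction} with $m=2$. Let $\|f\|_{L^2}=1$. If $n=2$, then $\iint_{\Br(f)}|u|^8\preceq T+N^4$ by \eqref{broad2} and \eqref{J2}. H\"older's inequality and \eqref{BD} give
$$
\iint_{\Br(f)}|u|^p\preceq T+T^{2-\frac p4}N^{p-4}.
$$
If $n=1$, then $J_V\lesssim1$ because $\alpha$ is positive definite, so $\iint_{\Br(f)}|u|^6\preceq T$. As $|u|\lesssim N^{1/2}$, the integral of $|u|^p$ over $\Br(f)$ is $\preceq T+TN^{p/2-3}$. If $n=0$, it equals $T$.

\section{Generic tori}

We now prove Theorem~\ref{generic}. Put
$$
\rho=\frac p2-2,\qquad\Theta=\max_{0\leq n\leq d}n(\rho-n),
$$
so that \eqref{conj} reads $\St_p(N,T)\preceq N^{d(\rho+1)-2}+TN^\Theta$.

\subsection{The case $p\geq2d+4$}

\begin{lem}\label{genJ}
Generically, $TJ_VX_V^{\rho-n}\preceq N^{d(\rho+1)-2}+TN^\Theta$ for all $V\in\mathcal V_N$ of dimension $n\leq\rho$.
\end{lem}

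\begin{proof}
Group the subspaces according to $n$ and to the dyadic sizes of the vectors $v_i$ of Section~\ref{sec:lower}. There are $(\log N)^{O(1)}$ groups. In each of them $X_V\sim X$ for some $X$, and there are $\lesssim\prod|v_i|^d\sim(N^n/X)^d$ subspaces.

For $Y\neq0$, the set of $\alpha\in\mathcal A$ with $|\alpha\cdot Y|\leq1/T$ has measure $O(1/(T|Y|))$. By \eqref{reduced}, the sum of $1/|Y|$ over the nonzero $Y$ with image in $V$ and $|Y|\leq N^2$ is $\preceq X^{n+1}/N^2$. We apply Borel--Cantelli to the sum of $T(J_V-1)$ over a group. Generically,
$$
TJ_V\preceq T+N^{nd-2}X_V^{n+1-d}.
$$
Since $1\leq X_V\lesssim N^n$, it follows that
$$
TJ_VX_V^{\rho-n}\preceq TN^{n(\rho-n)}+N^{nd-2}+N^{n(\rho+1)-2}.
$$
This is acceptable because $n\leq\min(d,\rho)$.
\end{proof}

Together with Theorem~\ref{main}, the lemma proves \eqref{conj} for $\rho\geq d$.

\subsection{The case $10\sqrt d+4\leq p<2d+4$}
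Here we also need a bound for the quantity $H$ in \eqref{broad1}.

\begin{lem}\label{cluster}
Fix integers $s,j\geq2$. Generically, and uniformly in $S$,
$$
H\preceq N^{2(j-2)}+N^{d(s-1)}T^{-1+\frac1j}.
$$
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the set of all matrices \eqref{centred} with $|k_i|\leq N$. By translation invariance, $|\mathcal Y|\lesssim N^{d(s-1)}$. There are $H$ elements of $\mathcal Y$ whose products with $\alpha$ lie in one interval of length $s/T$.

Call $(Y_1,\dots,Y_j)\in\mathcal Y^j$ \emph{separated} if each $Y_i$, $i\geq2$, is at distance at least $1$ from the affine span of the previous ones. Let $F(\alpha)$ be the number of separated tuples with $|\alpha\cdot(Y_i-Y_1)|\leq s/T$ for all $i$. Only $O(N^{2(j-2)})$ elements of $\mathcal Y$ lie within distance $1$ of an affine subspace of dimension at most $j-2$. Choosing the $Y_i$ one at a time, we find that either $H\lesssim N^{2(j-2)}$ or $F(\alpha)\geq(H/2)^j$.

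For a separated tuple, the vectors $Y_i-Y_1$ span a parallelepiped of volume at least $1$. So the tuple is counted by $F(\alpha)$ for a set of $\alpha\in\mathcal A$ of measure $O(T^{1-j})$. By Borel--Cantelli, $F(\alpha)\preceq|\mathcal Y|^jT^{1-j}$ generically.
\end{proof}

Now let $5\sqrt d\leq\rho<d$. Then $d>25$, $\rho>25$ and $\Theta\geq(\rho^2-1)/4$. By monotonicity and subadditivity in $T$, it suffices to prove that
$$
\St_p(N,T)\preceq TN^\Theta\qquad\text{for dyadic }T\sim N^\tau,\quad\tau=d(\rho+1)-2-\Theta .
$$
We use Proposition~\ref{reduction} with $m=\lfloor\rho\rfloor-2$. Let $\|f\|_{L^2}=1$. If $n\leq m$, then \eqref{broad2} and Lemma~\ref{genJ} give $\iint_{\Br(f)}|u|^p\preceq TN^\Theta$.

Suppose that $n>m$, so that $s=\lfloor\rho\rfloor$. Put
$$
\theta=\frac p2-s\in[2,3),\qquad y=\frac{2d+1+\rho}4,\qquad j=\lceil2\rho\rceil.
$$
We split $\Br(f)$ according to the size of $|u|$.

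\step{The set where $|u|^2>N^y$.}
We have
$$
d(d+1)-y(2d+1-\rho)=\frac{\rho^2-1}4\leq\Theta.
$$
So this set contributes $\preceq TN^\Theta$, by \eqref{large} with $\lambda^2=N^y$.

\step{The set where $|u|^2\leq N^y$.}
By \eqref{broad1}, this set contributes $\preceq THN^{y\theta}$. We insert the two terms of Lemma~\ref{cluster}. For the first, since $\rho\leq\rho^2/25$ and $d\leq\rho^2/25$,
$$
2(j-2)+y\theta\leq\frac{19\rho+6d-5}4\leq\frac{\rho^2-1}4\leq\Theta.
$$
For the second, we use $\tau\leq d(\rho+1)-\rho^2/4$, $j\geq2\rho$ and $\theta\geq2$:
\begin{align*}
d(s-1)-\tau+\frac\tau j+y\theta-\Theta&=2+\frac\tau j-(d-y)\theta\\
&\leq\frac52+\frac d{2\rho}+\frac{3\rho}8-\frac d2\leq\frac52+\frac d{50}-\frac d8<0.
\end{align*}
Hence $HN^{y\theta}\preceq N^\Theta$.

Proposition~\ref{reduction} now gives $\St_p(N,T)\preceq TN^\Theta$. Only countably many null sets of matrices $\alpha$ were discarded as $p$ varied, so Theorem~\ref{generic} is proved.

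\end{document}
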